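\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\let\d=\partial
\let\eps=\varepsilon
\let\wt=\widetilde
\def\R{\mathbb R}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up with small incompressible data]{Blow-up for the compressible Navier--Stokes equations with small incompressible data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Koch and Tataru, a divergence-free velocity field that is small in $BMO^{-1}$ generates a global incompressible flow. We show that this is false for compressible flows, however small the Mach number. For a viscous isentropic monatomic gas in $\R^3$ with initial density identically $1$, we construct smooth, compactly supported, divergence-free velocities, arbitrarily small in $\dot B^{-1}_{\infty,1}\cap W^{k,\infty}$, for which the density becomes infinite in finite time. The incompressible limit therefore breaks down at the endpoint of the scale of $L^p$ type critical spaces, even for perfectly prepared data.

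The initial flow emits a converging sound wave, which steepens on its way to the origin and ends in a self-similar implosion.
\end{abstract}
\maketitle

We consider a viscous isentropic monatomic gas filling $\R^3$. At Mach number $\eps$, its density and velocity obey
$$
\left\{\begin{array}{l}
\d_t\rho+\div(\rho u)=0,\\[.5ex]
\d_t(\rho u)+\div(\rho u\otimes u)-\cA u+\eps^{-2}\nabla P(\rho)=0,
\end{array}\right.\leqno(NSC_\eps)
$$
where $P(\rho)=\frac35\rho^{5/3}$ and $\cA=\mu\Delta+(\lambda+\mu)\nabla\div$, with constants $\mu>0$ and $\lambda+2\mu>0$. The formal limit as $\eps\to0$ is the incompressible Navier--Stokes system $(NS)$.

System $(NS)$ is globally well-posed for small data in the critical spaces
$$
\dot B^{1/2}_{2,1}\subset\dot B^{3/p-1}_{p,1}\subset\dot B^{-1}_{\infty,1}\subset BMO^{-1}\qquad(2\leq p\leq\infty),
$$
the last case being due to H.~Koch and D.~Tataru \cite{KT}. Here $\|u\|_{\dot B^s_{p,1}}=\sum_j2^{js}\|\dot\Delta_ju\|_{L^p}$, as in \cite{BCD}. Divided by $\mu$, each of these norms is a Reynolds number. One would like to know whether a slightly compressible fluid inherits this theory.

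Much of it does carry over. Global existence in the $L^2$ type critical framework is due to R.~Danchin \cite{D1}, and the incompressible limit in that framework was justified in \cite{D2,Fu}. High frequencies were allowed to lie in $L^p$ type spaces in \cite{CD,CMZ1,Ha}. R.~Danchin and L.~He \cite{DH}, whose work is our starting point, removed every $L^2$ assumption on the divergence-free part of the velocity. For $\rho_0=1$ and $\div u_0=0$, they obtain global solutions for all $\eps$, and convergence to $(NS)$, as soon as $u_0$ is small in $\dot B^{3/p-1}_{p,r}\cap\dot B^{-1}_{\infty,1}$ with $2\leq p\leq4$ and $r\leq p/(p-2)$. Z.~Guo, Z.~Song and M.~Yang \cite{GSY} have reached all $p<6$ for high frequencies, under a stronger condition on low frequencies. For $p\geq6$ the solution map is discontinuous \cite{CMZ2,IO}, but this does not tell whether small smooth data generate global solutions.

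Singular solutions of $(NSC_1)$ were first constructed by F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS}; see also \cite{BCG,CGSS} and, for monatomic gases, \cite{SWWZ}. In those works the gas is already imploding at the initial time: its density is far from constant and its Reynolds number is very large. We prove here that the same singularity can be reached from a homogeneous incompressible state with arbitrarily small Reynolds and Mach numbers.

\section{Main results}\label{s:main}

Let $\beta\in(5/4,3-\sqrt3)$ be the exponent of Theorem \ref{th:profile} below. We say that a solution \emph{implodes at time $T_*<\infty$} if $(\rho-1,u)\in C([0,T_*);H^k)$ for all $k$, $\rho>0$, and $(T_*-t)^{3(1-1/\beta)}\rho(t,0)$ has a positive limit as $t\to T_*$.

\begin{thm}\label{th:1}
For all $\delta>0$ and $k\in\mathbb N$, there exists $u_0\in C_c^\infty(\R^3)$ with
$$
\div u_0=0\quad\hbox{and}\quad\|u_0\|_{\dot B^{-1}_{\infty,1}}+\|u_0\|_{W^{k,\infty}}\leq\delta,
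$$
such that the solution of $(NSC_1)$ with data $(1,u_0)$ implodes in finite time.
\end{thm}

If $(\rho,u)$ solves $(NSC_1)$, then $(\rho,\eps^{-1}u)(t/\eps^2,x/\eps)$ solves $(NSC_\eps)$. Letting $\delta$ tend to $0$ slowly enough with $\eps$, we get:

\begin{cor}\label{c:1}
There are divergence-free fields $u_0^\eps\in C_c^\infty(\R^3)$ with
$$\|u_0^\eps\|_{\dot B^{-1}_{\infty,1}}+\|u_0^\eps\|_{L^2}+\eps\|u_0^\eps\|_{L^\infty}\longrightarrow0\quad\hbox{as }\eps\to0,$$
such that, for every $\eps$, the solution of $(NSC_\eps)$ with data $(1,u_0^\eps)$ implodes at a time $T_\eps$, and $T_\eps\to0$.
\end{cor}

For ill-prepared data, the same can happen with all derivatives of $u_0^\eps$ tending uniformly to zero.

\begin{thm}\label{th:2}
For every small $\eps$ there is a gradient field $u_0^\eps\in C_c^\infty(\R^3)$, with $\|u_0^\eps\|_{W^{k,\infty}}\leq C_k|\log\eps|^{-1/2}$ for all $k$, such that the solution of $(NSC_\eps)$ with data $(1,u_0^\eps)$ implodes at a time $T_\eps\leq C|\log\eps|^{-1/50}$.
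\end{thm}

Let us comment on these statements.
\begin{enumerate}
\item The data of Theorem \ref{th:1} generate small global solutions of $(NS)$. Since $\rho_0=1$, velocity and momentum coincide. Hence the theorem of \cite{DH} does not extend to $p=\infty$, nor that of \cite{KT} to $(NSC_\eps)$, whatever norms are used for the density and for the potential part of the data.
\item By Theorem \ref{th:2}, the uniform lifespan of \cite{KM} is lost if $H^k$ is replaced by its uniformly local version.
\item We do not treat finite $p$. Our data are finely tuned, and no stability is claimed (see \cite{CRS} on the instability of implosions). The exponent $5/3$ is used in the algebra of Section \ref{s:euler}.
\end{enumerate}

The mechanism is as follows. A modulated Beltrami flow of small amplitude $a$ is quickly dissipated, but its Reynolds stress leaves behind a sound wave (Section \ref{s:proof}). Sound of wavelength $R\gg1$ has amplitude $a^2/R$ and travels a distance $R^2$ before it is damped. Spherical focusing thus gains a factor $R$, so linear acoustics just fails to produce a large amplitude. However, nonlinear steepening accumulates over $\log R$ dyadic scales, and this logarithm compensates for the smallness of $a$ (Section \ref{s:wave}). To exploit it, we need an inviscid wave that comes from infinity into a gas at rest and implodes without forming any shock (Section \ref{s:euler}). We must also steer the unstable modes of the implosion, radial or not (Section \ref{s:collapse}).

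\subsection*{Notation}
By scaling, we assume that $\lambda+2\mu=1$. From now on, \emph{$t$ is the time remaining before the implosion}. More precisely, given a solution of $(NSC_1)$ and $\nu>0$, the function $V(t,x)=(3\rho^{1/3},-u)(T_*-t/\nu,x/\nu)$, which we rename $V=(\sigma,u)$, satisfies
\begin{equation}\label{eq:sys}
\cR_\nu(V):=\d_tV+A^j(V)\d_jV+\nu(0,\rho^{-1}\cA u)=0.
\end{equation}
Here $c=\sigma/3=\rho^{1/3}$, and the matrices $A^j(V)$, symmetric and linear in $V$, are given by
$$A^j(V)\d_j(\varsigma,\upsilon)=(u\cdot\nabla\varsigma+c\div\upsilon,\ u\cdot\nabla\upsilon+c\nabla\varsigma).$$
For $\nu>0$, System \eqref{eq:sys} is solved for \emph{decreasing} $t$. We use its classical local theory: Schwartz perturbations of $V_*=(3,0)$ remain so, and depend continuously on the data, as long as they are bounded in $H^3$ and $\sigma$ is bounded away from $0$.

We set $r=|x|$, $\omega=x/r$ and $y=r-t$, and identify a radial vector field with its radial component. To a potential $\phi$ we associate the state
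$$
\mathbf V_\nu[\phi]=(3c,\nabla\phi),\qquad\tfrac32(c^2-1)=-\d_t\phi-\tfrac12|\nabla\phi|^2-\nu\Delta\phi.
$$
The cut-off $\chi$ is smooth, even, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Apart from classical facts, we rely on the following result of F.~Shao, S.~Wang, D.~Wei and Z.~Zhang, whose proof includes one computer-assisted sign check.

\begin{thm}[{\cite[Theorems 1.1 and 2.1]{SWWZ}}]\label{th:profile}
There are $\beta\in(5/4,3-\sqrt3)$, $\eta>0$ and a smooth radial solution $V^s=t^{1/\beta-1}\mathcal V(x/t^{1/\beta})$ of $\cR_0(V)=0$ on $t>0$ such that, with $Z=r/t^{1/\beta}$,
\begin{gather}
\sigma\gtrsim(t^{1/\beta}+r)^{1-\beta},\qquad|\nabla^jV^s|\lesssim_j(t^{1/\beta}+r)^{1-\beta-j},\label{P1}\\
\beta t\bigl(\max(\d_ru,u/r)+|\d_rc|\bigr)\leq1-\eta,\label{P2}\\
\beta t(u+c)/r-1\ \hbox{ has the sign of }\ 1-Z,\label{P3}\\
ru>2\beta tc^2\ \hbox{ for }\ Z>1.\label{P4}
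\end{gather}
\end{thm}

In \cite{SWWZ}, our $\beta$ is called $r$, and $(\beta tu/r,\beta tc/r)$ is called $(w,\sigma)$. Property \eqref{P3} expresses the sign of $\Delta$ there. Property \eqref{P4} follows from their inequality $w>a(1+a)\sigma^2$, in which $a>1$ when $\beta>5/4$.

Using \eqref{P1}, we fix $Z_0\geq2$ such that $\beta t(|u|+c)\leq r/2$ for $Z\geq Z_0$.

\section{An inviscid flow joining the rest state to the implosion}\label{s:euler}

\begin{prop}\label{p:euler}
There is a radial solution $V^e=\mathbf V_0[\phi]$ of $\cR_0(V)=0$, smooth on $([0,\infty)\times\R^3)\setminus\{(0,0)\}$ and with $\sigma\geq2$, such that
$$V^e=V^s\ \hbox{ for }\ t,r\leq r_*,\qquad\phi=0\ \hbox{ for }\ r\leq t-t_2,$$
for some $r_*,t_2>0$. For large $r$, with $f=-r\d_t\phi$ and some constant $f_\infty$,
\begin{gather}
|V^e-V_*|\lesssim\frac1r,\quad|\nabla V^e|\lesssim\frac1{r(\log r+|y|)},\quad|\d^k_{t,x}(V^e-V_*)|\leq r^{-1+o(1)},\label{eq:e1}\\
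\d_rf\geq-Cr^{-2},\quad|(\d_t+\d_r)(r\phi)|\lesssim\frac1r,\quad|f-f_\infty|\lesssim y^{-3/4}\ \hbox{ if }y\geq C\log r.\label{eq:e2}
\end{gather}
\end{prop}

We prescribe the density on the axis $r=0$ and solve outward, exchanging the roles of time and space as in control theory \cite{Li}. Shocks are excluded by invariant regions in the spirit of Lax \cite{Lax}; see \cite{CEHS} for other such regions in radial supersonic flow.

\subsubsection*{Step 1: Characteristic identities}
Let $w=\sigma+u$, $v=\sigma-u$, $\d_\pm=\d_t+(u\pm c)\d_r$ and $D_\pm=(r/c)\d_\pm$. We call the curves of $\d_+$ outgoing and those of $\d_-$ incoming. The radial Euler equations read
\begin{equation}\label{eq:wv}
D_+w=D_-v=-2u.
\end{equation}
Introduce
$$
m=\frac uc,\qquad n=\frac{r/t-u}c,\qquad p=\frac{r\d_rw-u}c,\qquad q=\frac{r\d_rv+u}c\cdotp
$$
From \eqref{eq:wv} and its $r$-derivative we get
\begin{equation}\label{eq:char}
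\begin{aligned}
D_+u&=u-cq,&-D_-u&=u+cp,\\
D_+c&=cq/3-u,&-D_-c&=cp/3+u,\\
D_+m&=m+m^2-(1+m/3)q,\quad&-D_-m&=m-m^2+(1-m/3)p,\\
D_+n&=n-n^2+(1-n/3)q,&-D_-n&=n+n^2-(1+n/3)p,\\
D_+p&=2q-\tfrac23p^2,&-D_-q&=2p-\tfrac23q^2.
\end{aligned}
\end{equation}
Hence $X=p+6\log(1+\frac m3)$ and $Y=q+6\log\frac{n+3}4$ satisfy
\begin{equation}\label{eq:XY}
D_+X=-\frac23p^2+\frac{6m(1+m)}{3+m},\qquad-D_-Y=-\frac23q^2+\frac{6n(1+n)}{3+n}\cdotp
\end{equation}
Since $\log^2z\leq(z-1)^2/z$, we have
$$24\log^2\Bigl(1+\frac m3\Bigr)\leq\frac{8m^2}{3+m},\qquad24\log^2\frac{n+3}4\leq\frac{6(n-1)^2}{3+n}\cdotp$$
Therefore
\begin{gather}
D_+X\geq-\tfrac23X^2+8X\log(1+m/3)\quad\hbox{if }0\leq m\leq3,\label{eq:X}\\
-D_-Y>0\quad\hbox{if }Y=0\hbox{ and }n\geq1.\label{eq:Y}
\end{gather}

\subsubsection*{Step 2: Signs for the self-similar solution}
Consider a solution that is smooth at the axis, and let $g(t)=1/c(t,0)$. The equations give
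\begin{equation}\label{eq:axis}
u=rg'/g+O(r^3),\qquad p,\,q=-gg''r^2+O(r^3).
\end{equation}
For $V^s$ we have $g=Ct^{1-1/\beta}$, and $m,n,p,q$ depend only on $Z$. So $p,q>0$ for small $Z$.

Suppose that $\min(p,q)$ first vanishes at some $Z\leq1$. By \eqref{P2} and \eqref{P3}, $-D_-Z>0$ everywhere and $D_+Z\geq0$ for $Z\leq1$. As $-D_-q\geq-\frac23q^2$ up to that point, $q>0$ there. Then $p=0$ and $D_+p>0$, which is impossible at a first zero. Thus $p,q>0$ on $0<Z\leq Z_1$ for some $Z_1>1$.

Now \eqref{eq:char} and \eqref{P4} give $u>0$ for all $Z>0$, and then \eqref{eq:wv} gives $v>0$. By \eqref{P1}, $V^s$ extends smoothly to $t=0$, $r>0$. We have $u>0$ there too: otherwise $u(0,\cdot)=0$ and $\d_tu=3(\beta-1)c^2/r$ at $t=0$, contradicting \eqref{P4}. So $0<m<3$ up to $t=0$. Finally, for $Z\geq1$ we have $n>1$ by \eqref{P3}, and then $Y>0$ by \eqref{eq:Y}.

\subsubsection*{Step 3: The solution near the axis}
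For some small $t_1>0$, choose a smooth concave nondecreasing function $g$, equal to $1/c^s(t,0)$ for $t\leq2t_1$ and to $1$ for large $t$. The equations
$$c(\d_ru+2u/r)=-\d_t\sigma-u\d_r\sigma,\qquad c\,\d_r\sigma=-\d_tu-u\d_ru$$
determine recursively a formal power series in $r$ with $\sigma$ even, $u$ odd and $c(t,0)=1/g$. Realize it by Borel's lemma, and glue it to $V^s$ and $V_*$ with a partition of unity in $t$. Lemma \ref{l:fuchs}, applied to $(w,v)$, gives a smooth solution for small $r$, equal to $V^s$ for $t\leq t_1$ and to $V_*$ for $t$ larger than some $t_2$.

The functions $p/r^2$ and $q/r^2$ are smooth, are nonnegative on the axis by \eqref{eq:axis}, and satisfy
$$
\d_+\frac p{r^2}=\frac{2c}r\,\frac{q-p}{r^2}+O(1)\frac p{r^2},\qquad-\d_-\frac q{r^2}=\frac{2c}r\,\frac{p-q}{r^2}+O(1)\frac q{r^2}\cdotp
$$
Hence $e^{-Cr}\min(p,q)/r^2$ has no negative minimum if $C$ is large, and $p,q\geq0$ in the modified region. As $-\d_-(u/r)=(u^2+c^2p)/r^2$, we also have $u\geq0$ there, and then $v\geq3$.

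\subsubsection*{Step 4: Global extension}
We take the mass $\xi=\int_0^r\rho\,r'^2dr'$ as evolution variable. In the coordinates $(t,\xi)$ we have $\d_\pm=\d_t\pm\rho cr^2\d_\xi$ and $\d_\xi r=1/(\rho r^2)$. This makes \eqref{eq:wv} a diagonal hyperbolic system for $(w,v,r)$, even where the flow is supersonic. The constraint $\d_tr=u$ propagates, because $\d_\xi(r^2(\d_tr-u))=0$. As $\xi$ increases, $w$ is carried along $D_+$ and $v$ along $-D_-$.

We solve on $\{\xi\geq\xi_0,\ t\geq0\}$, with the data on $\xi=\xi_0$ given by Step 3. On $t=0$ we prescribe $X$, which amounts to a differential equation for $w(0,\cdot)$. By the method of characteristics \cite{LY}, the solution stays smooth as long as it is bounded in $C^1$ and $c$ is bounded below. It is at rest for $r\leq t-t_2$.

Let $\gamma_*$ be the outgoing characteristic issued from the origin, which starts as $Z=1$, and $\gamma_0$ the one issued from $(t,\xi)=(0,\xi_0)$. For $V^s$, \eqref{P3} shows that $Z$ decreases to $1$ along $\gamma_0$. So $Z<Z_1$ when $\gamma_0$ reaches some $\xi_1$, a fixed multiple of $\xi_0$. Take $\xi_0$ so small that the part of $\{\xi\leq\xi_1\}$ between $\gamma_0$ and $\gamma_*$ precedes the incoming characteristic through $(t_1,\xi_0)$. In this part the solution is $V^s$. In particular $p>0$, hence $X>0$, on its edge $\xi=\xi_1$.

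For $V^s$, the function $X(0,\cdot)$ is a constant $X_0$. We prescribe a smooth monotone function $X(0,\cdot)$, equal to $X_0$ near $\xi_0$ and to $0$ for $\xi\geq\xi_0+\delta$.

Consider the layer of outgoing characteristics issued from $[\xi_0,\xi_0+\delta]$. We claim that, for small $\delta$, it reaches $\xi=\xi_1$ with $0<m<3$ on the way and $X\geq0$ on arrival. Indeed, as long as $|p|,|q|\leq C_1$ in the layer, its width is $O(\delta)$. So $r,w,v,q$ differ by $O(\delta)$ from their values on $\gamma_0$ at the same $\xi$. Then \eqref{eq:XY} is a scalar differential equation for $X$ whose coefficients are $O(\delta)$-close to those on $\gamma_0$. If $X_0<0$, comparison gives $X\geq X|_{\gamma_0}-O(\delta)$. If $X_0\geq0$, \eqref{eq:X} gives $X\geq0$. Also $D_+X\leq12$. These bounds improve on $C_1$, if it was chosen large, and prove the claim.

We can now derive the a priori bounds.

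(a) \emph{On and after $\gamma_*$, we have $p,q,u\geq0$.} Both $D_+$ and $-D_-$ enter this region only through $\xi=\xi_0$, and the system for $(p,q)$ is cooperative. On $\gamma_*$ itself, \eqref{eq:char} then gives $p>0$, $u>0$ and $n>1$.

(b) \emph{Before $\gamma_*$, we have $n>1$ and $Y>0$.} This holds on $\gamma_*$, on $\xi=\xi_0$, and near $t=0$, where $n=+\infty$. At a first point of failure, \eqref{eq:Y} excludes $Y=0$. If $n=1$ and $Y>0$, then $D_+n=\frac23q>0$, which is excluded too.

(c) \emph{Before $\gamma_*$, we have $u>0$. Moreover $X\geq0$, except possibly in the part of $\{\xi\leq\xi_1\}$ already treated.} As long as $u\geq0$, \eqref{eq:wv} gives $v\geq3$, so $0\leq m<3$ and \eqref{eq:X} propagates $X\geq0$. In turn, $X\geq0$ gives $p\geq-2m$, whence
\begin{equation}\label{eq:ulow}
-D_-u\geq-u,
\end{equation}
so that $u$ cannot vanish.

Consequently $w$ is nonincreasing along $D_+$. On $t=0$, for $\xi\geq\xi_0+\delta$,
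\begin{equation}\label{eq:w0}
r\d_rw=c\bigl(m-6\log(1+m/3)\bigr)\in[-u,-u/3].
\end{equation}
Thus $3\leq v\leq w\leq C$, and $p\geq-C$. By \eqref{eq:char}, $\max(p,q)$ cannot exceed the larger of $3$ and its boundary values. On bounded ranges of $\xi$, (a) and (b) give $q\geq-C(1+|\log t|)$. As $\log^2t$ is integrable, the equation for $q$ then shows that $q$ is bounded. So the solution is global.

\subsubsection*{Step 5: Decay}
Follow an incoming characteristic from a point of the front $r=t-t_2$, with large radius $r_f$, back to $t=0$. Along it $\xi\approx r^3$ increases, and the speed is bounded. So $r\approx r_f$, and its $D_-$-length $\int c\,dt/r$ is bounded. By \eqref{eq:ulow} and \eqref{eq:wv}, we get $v-3\lesssim u$, and $u$ is at most a constant times its value at $t=0$. Hence $w-3\approx u$, and \eqref{eq:w0} reads $-r\d_rw\approx w-3$ on $t=0$. It follows that
\begin{equation}\label{eq:slow}
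|V(t,r)-V_*|\lesssim w(0,r)-3\longrightarrow0\quad\hbox{as }r\to\infty.
\end{equation}

This decay is too slow, so we change the boundary condition far out. Set
$$\Omega=X+3\log(w/3),\qquad\Omega_-=q+6\log(1-m/3)+3\log(v/3).$$
Then
\begin{equation}\label{eq:Om}
D_+\Omega=-\frac23p^2+\frac{6m^2}{3+m},\qquad-D_-\Omega_-=-\frac23q^2+\frac{6m^2}{3-m}\cdotp
\end{equation}
Take $r_1$ large, so that $e_1=\Omega(0,r_1)=3\log(w(0,r_1)/3)>0$ is small. For $r\geq r_1$ we use $r$ as evolution variable and prescribe $\Omega(0,r)=\theta(r)$. Here $\theta$ coincides with the former boundary value near $r_1$, has bounded derivatives, and is within a factor $2$ of $e_1(r_1/r)^{7/4}$. On the outgoing characteristics that cross $r=r_1$, the solution is unchanged, so $0\leq\Omega\leq C$ there.

Let $e=e_1r_1/r$, and assume that $|V-V_*|\leq C_0e$ from $r_1/4$ up to some radius. For $C_0$ large this holds up to $r_1$, by \eqref{eq:slow}. In the next lines, implicit constants do not depend on $C_0$, and $C_0^2e_1\ll1$.

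As $\Omega_-=0$ on the front, \eqref{eq:Om} gives $|\Omega_-|\lesssim C_0^2e^2$. On the outgoing characteristic issued from $(0,r_0)$, with $r_0\geq r_1$, we have
$$D_+(1/\Omega)=\tfrac23+O\bigl(C_0e/\Omega+C_0^2e^2/\Omega^2\bigr).$$
Since $e(r_0)^2\leq2e_1\theta(r_0)$, a continuity argument shows that the error integrates to $O(C_0^2e_1/\theta(r_0))$, and that
\begin{equation}\label{eq:ric}
1/\Omega\approx1/\theta(r_0)+\log(r/r_0).
\end{equation}
In particular, the $C^1$ norm stays bounded.

Next, let $B=\frac32(c^2-1)+\frac12u^2$ and $f=rB$. By \eqref{eq:char},
\begin{align*}
\d_+f&=(c+u)B+c^3\bigl((1-m)q-3m+m^2\bigr),\\
-\d_-f&=(c-u)B+c^3\bigl((1+m)p+3m+m^2\bigr).
\end{align*}
Up to $O(C_0^2e^2)$, we have $B=\sigma-3$, $q=\Omega_-+3m-B$ and $p=\Omega-3m-B$. So
\begin{equation}\label{eq:f}
\d_+f=O(C_0^2e^2),\qquad\d_rf=\tfrac12c^2(1+m)\Omega+O(C_0^2e^2).
\end{equation}
On $t=0$ this gives $|\d_rf|\lesssim\theta$. Hence $|f(0,r)|\lesssim e_1r_1$ and $f(0,r)=f_\infty+O(r^{-3/4})$. Integrating $\d_+f$, we get $|f|\lesssim e_1r_1$ everywhere, so $|\sigma-3|\lesssim e$. Finally $-D_-v=2(\sigma-v)$ gives $|v-3|\lesssim e$. This improves the assumption if $C_0$ is large, and the solution is global. We call it $V^e$.

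\subsubsection*{Step 6: The remaining estimates}
Along the characteristic issued from $(0,r_0)$, we have $y=r_0+O(\log r)$ and $f=f(0,r_0)+O(1/r_0)$. On those crossing $r=r_1$, the inequality $D_+\Omega\leq-\frac13\Omega^2+Cr^{-2}$ gives $\Omega\lesssim1/\log r$. With \eqref{eq:ric} and \eqref{eq:f}, this proves the first two bounds of \eqref{eq:e1} and the two bounds on $f$ in \eqref{eq:e2}.

Since $\d_tu+\d_rB=0$, the potential is given by $r\phi=\int_t^\infty f\,dt'$. Therefore
$$(\d_t+\d_r)(r\phi)=\int_t^{r+t_2}\bigl(\d_+f-(u+c-1)\d_rf\bigr)dt'.$$
This is $O(1/r)$, because $|\d_rf|\lesssim-\d_tf+Cr^{-2}$ and $f$ is bounded.

For higher derivatives, let $M_k(r)=1+\sup|\d_r^k(w,v)|$, the supremum being taken over $t\geq0$ and radii in $[r_1,r]$. Differentiate the equations $\d_+w=\d_-v=-2cu/r$ $k$ times, and interpolate on unit intervals in $r$. This gives
$$|\d_+\d_r^kw|+|\d_-\d_r^kv|\leq\Bigl(\frac Cr+\frac{C_k}{r\log r}\Bigr)M_k,$$
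with $C$ independent of $k$. On $t=0$, the boundary condition gives $|\d_r^kw|\leq C_kM_k/r$. By Gronwall's lemma, $M_k\leq C_kr^{C'}$ with $C'$ independent of $k$. Interpolating with $|V^e-V_*|\lesssim1/r$, and using the equation for time derivatives, completes the proof of Proposition \ref{p:euler}.\qed

\medbreak
Let $\gamma_2$ be the outgoing characteristic that leaves the axis at time $t_1$, and $\cS$ the closed strip between $\gamma_0$ and $\gamma_2$. By Steps 2--4, $X>0$ on $\cS\cap\{\xi=\xi_1\}$. Further out, \eqref{eq:X} gives $D_+(1/X)\leq2/3$. As $\Omega\geq X$ in $\cS$, we deduce from \eqref{eq:f} that
\begin{equation}\label{eq:strip}
|y|\lesssim\log r\quad\hbox{and}\quad\d_rf\gtrsim1/\log r\quad\hbox{in }\cS,\ \hbox{ for large }r.
\end{equation}
This strict monotonicity leaves room for perturbations. We now show that perturbations carried by $\cS$ can produce any polynomial irrotational perturbation near the implosion.

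Fix $t_0\leq r_*$ so small that, at time $t_0$, the ball $\cB_0=\{r\leq Z_0t_0^{1/\beta}\}$ lies in $\{r\leq r_*/2\}$, is strictly inside $\gamma_0$, and precedes the incoming characteristic that reaches the axis at time $t_1/4$. Let $\gamma_1$ be the outgoing characteristic issued from its boundary. We denote by $\cC$ the region $t\geq t_0$ inside $\gamma_1$, and by $\cC_t$ its time sections.

\begin{prop}\label{p:control}
Let $\dot\sigma_0$ and $\dot\phi_0$ be polynomials. There is a solution $\dot V$ in $\cC$ of the Euler equations linearized at $V^e$, equal to $(\dot\sigma_0,\nabla\dot\phi_0)$ on $\cB_0$ at time $t_0$, such that for all large $T$,
$$\bigl\|\dot V(T)-r^{-1}\d_y\dot F(r-T,\omega)\,(1,\omega)\bigr\|_{L^2(\cC_T)}\leq T^{-1+o(1)}.$$
Here $\dot F(y,\omega)$ is a smooth function, supported where $(T,T+y)\in\cS$, and each of its derivatives is bounded by $T^{o(1)}$.
\end{prop}
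\begin{proof}
By linearity, we may take $\dot V=(\varsigma H_l,\nabla(\psi H_l))$, where $\varsigma,\psi$ are radial and $H_l(\omega)$ is a spherical harmonic of degree $l$. The linearized Bernoulli law is $\d_t\psi+u\d_r\psi+c\varsigma=0$. Hence $\dot w=\varsigma+\d_r\psi=-\d_-\psi/c$ and $\dot v=\varsigma-\d_r\psi=-\d_+\psi/c$, and the equations read
\begin{equation}\label{eq:lin}
\d_+\dot w+\frac{2\dot w-\dot v}3\d_rw=\d_-\dot v+\frac{\dot w-2\dot v}3\d_rv=-\frac{w\dot w-v\dot v}{3r}+\frac{l(l+1)c}{r^2}\psi.
\end{equation}
This is a wave equation for $\psi$.

First solve it for $t\geq t_0$, with the data cut off outside $\cB_0$. Near the axis, $\psi\sim\sum_j\psi_j(t)r^{l+2j}$. Any $\psi_0$ determines such a formal solution, because $\Delta(r^{l+2j}H_l)=2j(2j+2l+1)r^{l+2j-2}H_l$. Cut off $\psi_0$ between the times $t_1/3$ and $t_1/2$, and apply Lemma \ref{l:fuchs} to $(\dot w,\dot v,\psi/r)$ as in Step 3. The Bernoulli law is preserved, since its $r$-derivative follows from \eqref{eq:lin}. We get a solution near the axis that is unchanged for $t\leq t_1/4$ and vanishes for $t\geq t_1$. Continue it in the variable $\xi$, keeping the former values of $\dot w$ on $t=t_0$. By finite speed of propagation, it is unchanged on $\cB_0$ at time $t_0$ and vanishes after $\gamma_2$.

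Let $M(r)$ be the supremum of $r'|\dot w|$ over the points of $\cS$ with radius $r'\leq r$. Integrating across the strip along $\d_-$ gives $|\psi|\lesssim Mr^{-1}\log r$ and $|\dot v|\lesssim Mr^{-2}\log r$. Then \eqref{eq:lin} and \eqref{eq:e1} yield $|\d_+(r\dot w)|\lesssim M/(r\log r)$, so that $M\lesssim(\log r)^C$. The differentiated equations have the same form. By induction and \eqref{eq:e1}, their additional source terms are bounded by $r^{-2+o(1)}$. Hence all derivatives of $r\dot w$, $r\psi$ and $r^2\dot v$ are bounded by $r^{o(1)}$.

By \eqref{eq:e1}, the distance between $\gamma_1$ and $\gamma_0$ at time $T$ is at least $(\log T)^{-C}$. It remains to take for $\dot F$ the function $r\psi(T,r)H_l$, cut off between these two curves.
\end{proof}

\section{The viscous collapse}\label{s:collapse}

The method of this section (damping of high derivatives by \eqref{P2}, spectral splitting, and Brouwer's theorem) is that of \cite{MRRS,BCG,CGSS}. We give a proof because we need a statement about prescribed families of data, and the fact that unstable modes are irrotational.

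Let $\cB=B(0,Z_0)$, $s=\log(t_0/t)$ and $\delta_0=4\beta-5>0$. To a perturbation $W$ we associate the function $\cW(s)$ on $\cB$ defined by $W=t^{1/\beta-1}\cW(s,x/t^{1/\beta})$. The Euler equations linearized at $V^s$ become an autonomous symmetric hyperbolic system $\d_s\cW=\cL\cW$. By the choice of $Z_0$, all its characteristics strictly leave $\cB$. So it defines, with no boundary condition, a strongly continuous semigroup on each $H^k(\cB)$.

\begin{lem}\label{l:spec}
Fix a large integer $K$ and let $\cH=H^{K-2}(\cB)$. There are $0<\alpha<\alpha'<\delta_0/\beta$ and a finite rank projection $\pi$ commuting with $e^{s\cL}$, such that $\|e^{s\cL}(1-\pi)\|\lesssim e^{-\alpha's}$ and the eigenvalues of $\cL$ on $\cH_u=\pi\cH$ have real part larger than $-\alpha$. The velocity component of every element of $\cH_u$ is a gradient.
\end{lem}
\begin{proof}
We have $\|\nabla^k\cW\|_{L^2(\cB)}^2=t^{(2k+2\beta-5)/\beta}\int_{Z\leq Z_0}|\nabla^kW|^2$. Apply $\d_s=-t\d_t$. Only two top order terms have a coefficient that grows with $k$. One comes from the power of $t$. The other is the commutator $2kt\,\d_iA^j\,\d_j\Xi\cdot\d_i\Xi$, where $\Xi=(\varsigma,\upsilon)$ runs over the components of $\nabla^{k-1}W$. Now
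\begin{multline*}
\d_iA^j\,\d_j\Xi\cdot\d_i\Xi=\d_iu^j\,\d_i\Xi\cdot\d_j\Xi+2\d_ic\,\d_j\varsigma\,\d_i\upsilon^j\\
+\d_ic\,\bigl(\d_i(\varsigma\,\d_j\upsilon^j)-\d_j(\varsigma\,\d_i\upsilon^j)\bigr).
\end{multline*}
By \eqref{P2}, the first line is at most $(1-\eta)|\nabla\Xi|^2/(\beta t)$. After an integration by parts, the second line is of lower order, and its boundary term is absorbed by the outgoing flux and a trace inequality. The total top order coefficient is thus at most $C-2k\eta/\beta$, with $C$ independent of $k$.

For $K$ large, interpolation and the $L^2$ estimate then give
$$\|e^{s\cL}\cW\|_\cH\leq Ce^{-s}\|\cW\|_\cH+C_s\|\cW\|_{L^2}.$$
As $\cH\subset L^2$ is compact, the essential growth bound is at most $-1$. The splitting follows from \cite[Theorem V.3.1]{EN}, applied to $e^{s/2}e^{s\cL}$.

The linearized vorticity $\varpi$ satisfies $(\d_t+u\cdot\nabla)\varpi=\varpi\cdot\nabla u-\varpi\div u$. We have $t\nabla u=(1-1/\beta)\mathrm{Id}+O(Z)$, and \eqref{P2} gives $\frac d{ds}\log Z\geq\eta/\beta$ along particle paths. So $\int Z\,ds$ is bounded along paths in $\cB$, and the rescaled vorticity $t\varpi$ is $O(e^{-(2-\beta)s/\beta})$. For data in $\cH_u$, it is also an exponential polynomial in $s$ whose exponents have real part larger than $-\alpha$. Since $\alpha<(2-\beta)/\beta$, it vanishes.
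\end{proof}

We endow $\cH_u$ with a Euclidean norm $|\cdot|$ for which $\cL+\alpha$ is positive definite. Polynomials being dense, Lemma \ref{l:spec} provides a linear map from $z\in\cH_u$ to polynomial data $(\dot\sigma_0,\nabla\dot\phi_0)$ at time $t_0$, whose rescaled version has projection $z$. We denote by $\dot V_z$ and $\dot F_z$ the corresponding objects of Proposition \ref{p:control}, chosen linear in $z$.

\begin{prop}\label{p:collapse}
Let $\zeta\to0$ and $\nu=o(\zeta)$. Assume that the following holds uniformly for $z\in\cH_u$ with $|z|\leq2\zeta$.
\begin{itemize}
\item $\bar V_z$ is defined for $0<t\leq t_0$ and equals $V^s$ for $r\leq r_*/2$. On $\{r\geq r_*/2\}$ it is bounded in $W^{K+2,\infty}$, satisfies $\bar\sigma\geq1$, and $\sup_t\|\cR_\nu(\bar V_z)\|_{H^K}\to0$.
\item The data $V_z(t_0)$ are continuous in $z$, and $W=V_z-\bar V_z$ satisfies $\|W(t_0)\|_{H^K}\to0$, $\|\cW(0)\|_\cH\lesssim\zeta$ and $\pi\cW(0)=z+o(\zeta)$.
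\end{itemize}
Then, for $\zeta$ small, there is some $z$ for which the solution $V_z$ of \eqref{eq:sys} exists on $(0,t_0]$ and $\|\cW(s)\|_\cH\to0$ as $s\to\infty$. In particular, it implodes.
\end{prop}
\begin{proof}
\emph{Step 1: A global energy estimate.} Set
$$\ell=\max\bigl(t^{1/\beta},\min(r,r_*/2)/Z_0\bigr),\qquad\Theta_j=\ell^{2j+2\beta-5}\exp(Qt\ell^{-\beta}),$$
with $Q$ a large constant, and
$$E_j=\int\Theta_j|\nabla^jW|^2,\quad D_j=\int\ell^{-\beta}\Theta_j|\nabla^jW|^2,\quad E=\sum_{j\leq K}E_j,\quad D=\sum_{j\leq K}D_j.$$
We have $\bar\sigma\approx\ell^{1-\beta}$ and $|\nabla^j\bar V|\lesssim\ell^{1-\beta-j}$. Sobolev's inequality on balls of radius $\ell$ gives $|\nabla^jW|\lesssim E^{1/2}\ell^{1-\beta-j}$ for $j\leq K-2$. Assume that $E$ is small. Apply $\nabla^j$ to the equation for $W$ and multiply by $\Theta_j\nabla^jW$. The contributions to $-dE_j/dt$ are the following.

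Up to lower order derivatives, the linear inviscid terms and the derivatives of the power of $\ell$ give at most $C\ell^{-\beta}\Theta_j|\nabla^jW|^2$, with $C$ independent of $Q$. For $Z>Z_0$ they are absorbed by the derivatives of the exponential, because
$$-\d_t(t\ell^{-\beta})+(|\bar u|+\bar c)|\nabla(t\ell^{-\beta})|\leq-\tfrac12\ell^{-\beta}.$$
For $Z<Z_0$ the exponential is constant, and the computation of Lemma \ref{l:spec} gives a negative coefficient when $j=K$. The nonlinear inviscid terms give $O(E^{1/2}D)$.

Since $\nu\rho^{-1}\approx\nu\ell^{\delta_0}\ell^{2-\beta}$, the viscous terms involving $W$ give $O(\nu D)$. Here the terms with $j+1$ derivatives of the velocity are absorbed by the dissipation.

The residual gives $D^{1/2}\mathfrak r$, where $\mathfrak r^2=\sum_j\int\ell^\beta\Theta_j|\nabla^j\cR_\nu(\bar V)|^2$. For $r\leq r_*/2$ the integrand is $O(\nu^2\ell^{2\delta_0-3-\beta})$. As $\delta_0>0$, we get $\int_0^{t_0}\mathfrak r^2dt\to0$.

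Altogether, for some $c_0>0$,
$$-\frac{dE_j}{dt}+c_0D_j\leq C\Bigl(\sum_{i<j}D_i+\frac{1_{j<K}}t\|\nabla^j\cW\|^2_{L^2(\cB)}+(E^{1/2}+\nu)D+D^{1/2}\mathfrak r\Bigr).$$
Sum over $j$ with rapidly decreasing coefficients, and interpolate the local terms between $L^2(\cB)$ and $H^K(\cB)$. As long as $E$ is small, we obtain
\begin{equation}\label{eq:E}
E(t)\leq o(1)+C\int_0^s\|\cW\|_{L^2(\cB)}^2\,ds'.
\end{equation}

\emph{Step 2: The choice of $z$.} On $\cB$ we have $\d_s\cW=\cL\cW+\mathcal G$, with
$$\|\mathcal G\|_\cH\lesssim E^{1/2}\|\cW\|_\cH+\nu e^{-\delta_0s/\beta}.$$
Let $s_z$ be the first time at which $|\pi\cW(s)|\geq\zeta e^{-\alpha s}$. Before $s_z$, Duhamel's formula for $(1-\pi)\cW$, \eqref{eq:E} and a continuity argument give $\|\cW\|_\cH\lesssim\zeta e^{-\alpha s}$ and $E=o(1)$. In particular the solution persists, and $\|\mathcal G\|_\cH=o(\zeta)e^{-\alpha s}$. Hence $|e^{\alpha s}\pi\cW|$ has a positive derivative when it reaches $\zeta$.

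If all the $s_z$ were finite, they would thus depend continuously on $z$. The map $z\mapsto\pi\cW(s_z)$ would be continuous and nonvanishing on $\{|z|\leq2\zeta\}$, and equal to $z+o(\zeta)$ on the boundary, where $s_z=0$. This contradicts Brouwer's theorem.
\end{proof}

\section{The converging sound wave}\label{s:wave}

Let $L$ be a large parameter, $N$ a large integer to be fixed below, and
\begin{gather*}
R=e^L,\qquad\nu=L^{1.1}/R,\qquad T=L^N,\qquad h=L^{0.56},\\
\kappa=10^{-3},\qquad\Lambda=L^{1+\kappa},\qquad\zeta=L^{-\kappa/8}.
\end{gather*}
At time $R$, the wave will have thickness $\Lambda$ and will be smooth at scale $h$. The two relations that matter are $\Lambda\ll\nu R\ll h^2$. The first says that its Reynolds number is small, and the second that diffusion hardly affects it.

In this section, the exponents in bounds of the form $L^C$ do not depend on $N$, and $o(1)$ refers to $L\to\infty$ with $N$ fixed. Errors are measured by
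$$\|W\|_{t,d}=\sum_{|I|\leq K}\Bigl\|\max\Bigl(1,\frac{t-r}d\Bigr)\Gamma^IW\Bigr\|_{L^2},$$
where $\Gamma$ stands for the $\d_j$ and for the Lie derivatives along rotations.

\begin{prop}\label{p:wave}
For $L$ large, there are smooth functions $\mathsf F_z(y,\omega)$, continuous in $z$ for $|z|\leq2\zeta$ and supported in $|y|\leq2\Lambda$, with
\begin{equation}\label{eq:Fz}
|(h\d_y)^k(L^{-1}\d_\omega)^j\d_y\mathsf F_z|\leq C_{j,k},
\end{equation}
and with the following property. If a continuous family of data at time $R$ satisfies
\begin{equation}\label{eq:target}
\bigl\|V_z(R)-\bigl(3,\nabla(2r^{-1}\mathsf F_z(r-R,\omega))\bigr)\bigr\|_{R,L^2}\leq R^{-1/4},
\end{equation}
then, for some $z$, the solution of \eqref{eq:sys} exists on $(0,R]$ and implodes at $t=0$.
\end{prop}

\subsubsection*{Step 1: The profile at time $T$}
Let $f_1(y)=f(T,T+y)$, extended by $0$ for $y\leq-t_2$. Let $f_2=f_1$ for $y\leq0$, and
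$$f_2=\chi(y/L^\kappa)f_1+(1-\chi(y/L^\kappa))f_\infty\quad\hbox{for }y\geq0.$$
By \eqref{eq:e2}, we have $f_1\leq f_\infty+C/T$, hence $f_2'\geq-C/T$. Set $F_i=\int_{-\infty}^yf_i$.

We add a small precursor, whose role is to round off the corners of the wave. Let $G=\chi(y/\Lambda)G_0$, where $G_0''=L^{-\kappa}\langle y\rangle^{-7/4}$ and $G_0'(-\infty)=G_0(0)=0$. Define
$$F^\sharp=\chi(y/\Lambda)F_2+G+\dot F_z,\qquad f^\sharp=\d_yF^\sharp.$$
By \eqref{eq:strip}, $|\d_y^2\dot F_z|\leq\zeta L^{o(1)}\leq f_2'$ on the support of $\dot F_z$. So $f^\sharp$ is bounded, and:
\begin{itemize}
\item for $|y|\leq2L^\kappa$, $\d_yf^\sharp\geq L^{-3\kappa}$ and all derivatives of $f^\sharp$ are at most $L^{o(1)}$;
\item for $2L^\kappa\leq|y|\leq\Lambda$, $\d_yf^\sharp=L^{-\kappa}\langle y\rangle^{-7/4}$;
\item for $|y|\geq\Lambda$, $|\d_y^kf^\sharp|\lesssim\Lambda^{-k}$.
\end{itemize}
Moreover $\d_yf^\sharp\gtrsim L^{-\kappa}\langle y\rangle^{-7/4}$ in the first region as well.

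\subsubsection*{Step 2: The Burgers equation}
With $\tau=\log t$, a weak spherical wave with potential $r^{-1}F(\tau,y,\omega)$ is governed by
\begin{equation}\label{eq:burgers}
\d_\tau F+\tfrac23(\d_yF)^2+\tfrac12\nu e^\tau\d_y^2F=0
\end{equation}
(see \cite{Ho} for $\nu=0$). We need a solution on $[\log T,L]$ that starts from $F^\sharp$. This is a backward parabolic problem, which we only solve approximately.

Let $F^0$ be the solution for $\nu=0$, and $\tau'=\tau-\log T$. Then $f^0=\d_yF^0$ equals $f^\sharp(y_0,\omega)$ at $y=y_0+\frac43\tau'f^\sharp(y_0,\omega)$. By Step 1, the Jacobian $J=1+\frac43\tau'\d_{y_0}f^\sharp$ is at least $1/2$. So $F^0$ is smooth, is supported in $|y|\leq2\Lambda$, and has derivatives $O(L^C)$. Also $|\d_yf^0|\lesssim\min(L,1/\tau')$, whence
\begin{equation}\label{eq:lip}
\int_{\log T}^L\|\d_yf^0\|_{L^\infty}\,d\tau\leq C\log L.
\end{equation}

Let $\varrho=L^{-5\kappa}\langle y_0\rangle$. By Step 1, applying the operators $\varrho\d_{y_0}$ and $L^{-1}\d_\omega$ any number of times gives $O(1)$ on $f^\sharp$ and $O(J)$ on $J$. For $\tau\geq L/3$ and $|y_0|\leq\Lambda$,
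$$J\varrho\gtrsim L^{-5\kappa}\bigl(\langle y_0\rangle+L^{1-\kappa}\langle y_0\rangle^{-3/4}\bigr)\gtrsim L^{4(1-\kappa)/7-5\kappa}\geq h,$$
and $J\varrho\geq h$ is obvious for $|y_0|\geq\Lambda$. Now $h\d_y=\frac h{J\varrho}\varrho\d_{y_0}$, and $\d_\omega$ at fixed $y$ equals $\d_\omega-\frac43\tau'(\d_\omega f^\sharp)\d_y$. Hence, for $\tau\geq L/3$, $f^0$ is bounded with all its \emph{scaled derivatives} $h\d_y$ and $L^{-1}\d_\omega$.

Let $\chi_1(\tau)$ increase smoothly from $0$ to $1$ on $[L/3,L/3+1]$. For $i\geq1$, define $F^i$, vanishing for $\tau\leq L/3$, by
$$\bigl(\d_\tau+\tfrac43f^0\d_y\bigr)F^i=-\tfrac12\nu e^\tau\chi_1\d_y^2F^{i-1}-\tfrac23\sum_{0<j<i}\d_yF^j\,\d_yF^{i-j}.$$
The scaled derivatives commute with the left-hand side up to $O(1/h)$. By induction, $F^i$ and its scaled derivatives are therefore $O(h(\nu e^\tau/h^2)^i)$. As $\nu R/h^2=L^{-0.02}$, the sum $F=\sum_{i\leq100N}F^i$ solves \eqref{eq:burgers} up to $O(L^{C-N})$, with any fixed number of derivatives. We set $\mathsf F_z=F|_{\tau=L}$, which satisfies \eqref{eq:Fz}.

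To have constant density at time $R$, we need a second wave travelling the other way. Let $\wt F$ be an approximate solution on $[L,L+\log2]$ of \eqref{eq:burgers} with $\nu$ replaced by $-\nu$, and with $\wt F|_{\tau=L}=-\mathsf F_z$. It is obtained by $100N$ Picard iterations, each of which gains a factor $O(\nu R/h^2+1/h)$. It has the same support, bounds and accuracy as $F$.

\subsubsection*{Step 3: From time $R$ to time $T$}
Let
$$\phi^c=-r^{-1}\wt F\bigl(\log(2R-t),r+t-2R,\omega\bigr),\qquad V^{\rm far}=\mathbf V_\nu\bigl[r^{-1}F(\log t,y,\omega)+\phi^c\bigr].$$
For any potential $\varphi$, the second component of $\cR_\nu(\mathbf V_\nu[\varphi])$ is $\nu(\rho^{-1}-1)\nabla\Delta\varphi$. The first one, multiplied by $-c$, is
\begin{equation}\label{eq:pot}
\d_t^2\varphi-\Delta\varphi+\nu\Delta\d_t\varphi+2\nabla\varphi\cdot\nabla\d_t\varphi+\tfrac23\d_t\varphi\,\Delta\varphi,
\end{equation}
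plus cubic terms and $\nu$ times quadratic terms. For $\varphi=F/r$, Expression \eqref{eq:pot} is $-2t^{-2}$ times the $y$-derivative of the left-hand side of \eqref{eq:burgers}, up to $O(L^Ct^{-3})$. The same computation applies to $\phi^c$, with $2R-t$ in place of $t$. The two waves overlap only during a time $O(\Lambda)$. Therefore
$$\int_T^R\|\cR_\nu(V^{\rm far})\|_{t,L^2}\,dt\leq L^C\int_T^R\Bigl(\frac1{t^2}+\frac{L^{-N}}t\Bigr)dt+\frac{L^C}R\leq L^{C-N}.$$
At $t=R$, the leading terms in the time derivatives of the two potentials cancel. So $V^{\rm far}(R)$ is within $L^C/R$ of the state in \eqref{eq:target}. By \eqref{eq:lip}, Lemma \ref{l:stab} applies with $d=L^2$ and $M=L^C$. For $N$ large, $V_z$ thus exists on $[T,R]$, and
\begin{equation}\label{eq:atT}
\|V_z(T)-V^{\rm far}(T)\|_{T,1}\leq L^{C-N}.
\end{equation}
We fix $N$ so that this error, and the errors $L^C/T$ below, are at most $1/L$.

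\subsubsection*{Step 4: From time $T$ to time $t_0$}
The precursor generates the free wave $\phi^p=(G(r-t)-G(-r-t))/r$. With $y_-=\max(-y,0)$, it satisfies
\begin{equation}\label{eq:pre}
|\d_{t,x}^{k+1}\phi^p|\lesssim L^{-\kappa}\langle t+r\rangle^{-1}\langle y\rangle^{-k}\langle y_-\rangle^{-3/4}.
\end{equation}
For $r\leq\langle t\rangle/2$, this follows from the formula $\phi^p=\int_{-1}^1G'(br-t)\,db$. We compare $V_z$ with
$$V^{\rm mid}=\mathbf V_0\bigl[\chi(y/\Lambda)\phi+\phi^p+\phi^c\bigr],$$
where $\phi$ is given by Proposition \ref{p:euler}.

On $[t_0,T]$, the viscous term and the distant wave $\phi^c$ contribute at most $R^{-1/2}$ to the norm of the residual. The rest of the residual is radial, is supported in $|y|\leq2\Lambda$, and is computed from \eqref{eq:pot} with $\nu=0$. For $y\leq\Lambda$, it consists of nonlinear terms containing $\phi^p$. By \eqref{eq:e1} and \eqref{eq:pre}, they are
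$$O\bigl(L^{-\kappa}\langle t+r\rangle^{-2}\langle y\rangle^{-1}\langle y_-\rangle^{-1}\bigr).$$
For $\Lambda\leq y\leq2\Lambda$, the nonlinear terms are $O(\Lambda^{-1}r^{-2})$. By \eqref{eq:e2}, so is the commutator
$$[\d_t^2-\Delta,\chi(y/\Lambda)]\phi=-\frac2{\Lambda r}\chi'(y/\Lambda)(\d_t+\d_r)(r\phi).$$
By interpolation, derivatives cost a factor $L^{o(1)}$. With $d=t_2+1$, we conclude that
\begin{equation}\label{eq:resmid}
\|\cR_\nu(V^{\rm mid})\|_{t,d}\leq L^{-\kappa+o(1)}/\langle t\rangle.
\end{equation}

At time $T$, \eqref{eq:e2} gives $\d_r(r\phi)=f_1+O(1/T)$. Up to $L^C/T$ in norm, we thus have
$$V^{\rm far}-V^{\rm mid}=r^{-1}\d_y\bigl(\chi(y/\Lambda)(F_2-F_1)+\dot F_z\bigr)(1,\omega).$$
Now $f_2-f_1$ vanishes for $y\leq L^\kappa$ and is $O(y^{-3/4})$ beyond. So $W=V_z-V^{\rm mid}$ satisfies
\begin{equation}\label{eq:WT}
\|W(T)-r^{-1}\d_y\dot F_z\,(1,\omega)\|_{T,d}\leq L^{-\kappa/4+o(1)}=\zeta^2L^{o(1)}.
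\end{equation}
By \eqref{eq:e1} and \eqref{eq:pre}, we have $\int_{t_0}^T\|\nabla V^{\rm mid}\|_{L^\infty}dt\lesssim\log\log T$, and $|V^{\rm mid}-V_*|\lesssim L^{-\kappa}/t$ for $r\leq t-d$. Hence Lemma \ref{l:stab} applies with $M=L^{o(1)}$. The solution exists on $[t_0,T]$, and
\begin{equation}\label{eq:Wmid}
\|W(t)\|_{t,d}\leq\zeta L^{o(1)},\qquad\|W(t)\|_{W^{1,\infty}}\leq\zeta L^{o(1)}/t.
\end{equation}

\subsubsection*{Step 5: The unstable modes}
In $\cC$, we have $V^{\rm mid}-V^e=O(L^{-\kappa}/t)$ in $C^1$. By \eqref{eq:resmid} and \eqref{eq:Wmid}, $W-\dot V_z$ solves there the Euler equations linearized at $V^e$, with a source of norm at most $\zeta^2L^{o(1)}/t$ in $L^2(\cC_t)$. For decreasing $t$, the flux through the characteristic boundary $\gamma_1$ has the good sign. The $L^2$ estimate, \eqref{eq:WT} and Proposition \ref{p:control} therefore give
$$\|(W-\dot V_z)(t_0)\|_{L^2(\cB_0)}\leq\zeta^2L^{o(1)}.$$
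Interpolating with \eqref{eq:Wmid}, we obtain $V_z-V^s=\dot V_z+o(\zeta)$ in $H^{K-2}(\cB_0)$ at time $t_0$.

For $0<t\leq t_0$, let $\bar V_z$ be defined like $V^{\rm mid}$, with $\phi^p$ replaced by $(1-\chi(2r/r_*))\phi^p$. It equals $V^s$ for $r\leq r_*/2$, and elsewhere its residual tends to $0$ in $H^K$, as in \eqref{eq:resmid}. All the assumptions of Proposition \ref{p:collapse} are fulfilled, and Proposition \ref{p:wave} follows.\qed

\section{The proof of the main theorems}\label{s:proof}

\subsection{Ill-prepared data}
Take exactly the data appearing in \eqref{eq:target}, with the value of $z$ given by Proposition \ref{p:wave}. Choose $L$ so that $\eps=\nu/h=L^{0.54}e^{-L}$. After rescaling, we get a solution of $(NSC_\eps)$ with initial density $1$ and initial velocity
$$u_0^\eps(x)=-\eps^{-1}\bigl(\nabla(2\mathsf F_z/r)\bigr)(hx).$$
By \eqref{eq:Fz}, each derivative of $u_0^\eps$ is $O(1/(\eps R))=O(L^{-0.54})$. The implosion occurs at time $\eps^2R/\nu=L^{-0.02}$. As $L\sim|\log\eps|$, Theorem \ref{th:2} is proved.\qed

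\subsection{Incompressible data}
It remains to produce the state \eqref{eq:target} from a divergence-free flow. The idea that Reynolds stresses generate sound goes back to Lighthill \cite{Lig}. Modulated Beltrami flows are used to prescribe stresses in \cite{DS}, and a transfer from high to low frequencies also underlies \cite{BP}. In this subsection, $(s,\mathsf x)$ are the original variables of $(NSC_1)$, $u$ is the original velocity, and $x=\nu\mathsf x$.

\subsubsection*{Step 1: The periodic problem}
On $\mathbb T^3$, with mean value $\langle\cdot\rangle$, let
$$\mathbf U(\vartheta)=(\sin\vartheta_3+\cos\vartheta_2,\ \sin\vartheta_1+\cos\vartheta_3,\ \sin\vartheta_2+\cos\vartheta_1).$$
Then $\curl\mathbf U=\mathbf U$ and $\langle\mathbf U\otimes\mathbf U\rangle=\mathrm{Id}$. For small $a\in\R$, let $\cU^0=(\rho^0,u^0)(s,\vartheta;a)$ be the solution of $(NSC_1)$ with data $(1,a\mathbf U)$. By the energy method of \cite{MN} and Poincar\'e's inequality, it is global and tends exponentially to $(1,0)$, with all its derivatives in $(\vartheta,a)$. Consider
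$$\int_0^\infty\bigl\langle\rho^0u^0\otimes u^0+(P(\rho^0)-P(1))\,\mathrm{Id}\bigr\rangle\,ds.$$
A rotation of the cube maps $\mathbf U$ to another sum of three unit helical waves along the axes, with the same helicity, that is, to a translate of $\mathbf U$. So this matrix is invariant under such rotations, and equals $\Pi(a)\,\mathrm{Id}$ for some smooth function $\Pi$.

We have $u^0=ae^{-\mu s}\mathbf U+O(a^2)$, and $\rho^0-1=O(a^2)$ has mean zero. Hence $\Pi(a)=a^2/(2\mu)+O(a^3)$, and $\Pi$ is invertible for small $a>0$.

\subsubsection*{Step 2: The data}
By \eqref{eq:Fz}, $|2\mathsf F_z/(\nu r)|\lesssim\Lambda/(\nu R)=L^{-0.099}$. We may thus set
$$
a_z(x)=\chi\Bigl(\frac r{2R}\Bigr)\,\Pi^{-1}\Bigl(L^{-0.08}+\frac{2\mathsf F_z(r-R,\omega)}{\nu r}\Bigr),
$$
and define
$$\Psi(\mathsf x)=a_z(\nu\mathsf x)\mathbf U(\mathsf x),\qquad u_{0,z}=\curl\Psi.$$
The field $u_{0,z}$ is smooth, compactly supported and divergence-free. We have $|a_z|\lesssim L^{-0.04}$ and $|\Gamma^Ia_z|\leq L^{C_I}$. Hence $\|u_{0,z}\|_{W^{k,\infty}}\leq C_kL^{-0.04}$, which also controls the high frequencies in $\dot B^{-1}_{\infty,1}$. For the low frequencies, write $\Psi=\curl\Psi-\nu(\nabla a_z)(\nu\mathsf x)\times\mathbf U$. Bernstein's inequality gives
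$$\sum_{j\leq0}2^{-j}\|\dot\Delta_ju_{0,z}\|_{L^\infty}\lesssim\|\Psi\|_{L^\infty}+\nu\|(\nabla a_z)(\nu\,\cdot)\|_{L^7}\lesssim L^{-0.04}+L^CR^{-1/7}.$$
So, for $L$ large, all the $u_{0,z}$ satisfy the smallness condition of Theorem \ref{th:1}.

\subsubsection*{Step 3: The initial layer}
On $0\leq s\leq S=L^2$, we seek an approximate solution $\sum_{i\leq n}\nu^i\cU^i(s,x,\vartheta)$, to be evaluated at $x=\nu\mathsf x$ and $\vartheta=\mathsf x$. Substitute $\nabla_\vartheta+\nu\nabla_x$ for the gradient and identify powers of $\nu$. The first term is $\cU^0(s,\vartheta;a_z(x))$. Each $\cU^i$ with $i\geq1$ solves the periodic system linearized at $\cU^0$, with a source determined by the previous terms. The data are $(0,\nabla a_z\times\mathbf U)$ for $i=1$, and zero for $i\geq2$. These terms vanish where $a_z$ is locally constant.

By induction, with all their derivatives in $\vartheta$ and their $\Gamma$-derivatives in $x$,
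$$\cU^i=O\bigl(L^{C_i}\langle s\rangle^{C_i}\bigr),\qquad\nabla_\vartheta\cU^i=O\bigl(L^{C_i}e^{-c_is}\bigr)\quad\hbox{with }c_i>0.$$
Indeed, the source has these two properties. The first bound follows from the energy estimate, since $\cU^0-(1,0)$ decays exponentially. The function $\nabla_\vartheta\cU^i$ has mean zero and solves the linearized system with an exponentially decaying source, so the dissipative estimate of \cite{MN} gives the second bound.

Averaging the mass and momentum equations in $\vartheta$, we find at order $\nu$ that
$$\d_s\langle\rho^1\rangle=0,\qquad\d_s\langle\rho^0u^1+\rho^1u^0\rangle=-\div_x\bigl\langle\rho^0u^0\otimes u^0+P(\rho^0)\,\mathrm{Id}\bigr\rangle.$$
At time $S$, the factors $e^{-c_iS}$ are smaller than any power of $\nu$. Up to such errors, the approximate solution is then
$$\bigl(1,-\nu\nabla_x\Pi(a_z)\bigr)+\sum_{2\leq i\leq n}\nu^i\langle\cU^i\rangle.$$
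For $r\leq2R$, we have $\nu\nabla\Pi(a_z)=\nabla(2\mathsf F_z/r)$. For $r\geq2R$, it is $O(\nu/R)$. The sum is $O(\nu^2L^{C_n})$ and is supported in $R-2\Lambda\leq r\leq4R$, where the weight of $\|\cdot\|_{R,L^2}$ equals $1$. Both errors are thus at most $L^{C_n}R^{-1/2}$ in that norm.

It remains to compare with the exact solution. In the variable $\mathsf x$, the residual is $O(\nu^{n+1}L^{C_n})$ with its derivatives, and is supported in $|\mathsf x|\leq4R/\nu$. The gradient of the approximate solution is bounded in $L^1(0,S;W^{K+1,\infty})$. By the standard $H^K$ energy estimate, with the weight $\langle\nu\mathsf x\rangle^K$, the solution with data $(1,u_{0,z})$ exists on $[0,S]$. Converted to the norm $\|\cdot\|_{R,L^2}$, its distance to the approximate solution is at most $R^{C_K}\nu^n$, with $C_K$ independent of $n$. We take $n$ large.

Hence the states $V_z(R)=(3\rho^{1/3},-u)(S,x/\nu)$ satisfy \eqref{eq:target}, and they depend continuously on $z$. By Proposition \ref{p:wave}, one of these solutions implodes at time $T_*=S+R/\nu$. Theorem \ref{th:1} is proved.\qed

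\section{Appendix}

The first lemma is a standard Fuchsian argument; compare \cite{Re}.

\begin{lem}\label{l:fuchs}
Consider the system $\d_rU+\mathsf D(t,r,U)\d_tU=r^{-1}\mathsf G(t,r,U)$, with $\mathsf D$ and $\mathsf G$ smooth and $\mathsf D$ real and diagonal. Let $U^a$ be smooth up to $r=0$. Assume that it solves the system up to an error which vanishes to infinite order at $r=0$, and which is zero for $t$ outside a compact interval $I$. Then, for small $r$, there is a smooth solution $U$ such that $U-U^a$ vanishes to infinite order at $r=0$ and is supported in $\operatorname{dist}(t,I)\leq Cr$.
\end{lem}
\begin{proof}
Solve for $r\geq\delta$, with $U=U^a$ at $r=\delta$. The difference $W=U-U^a$ has the stated support, by finite speed of propagation. As long as $\|W\|_{H^2_t}$ is small, the usual tame energy estimates give, for all $k\geq2$ and all $n$,
$$\frac d{dr}\|W\|_{H^k_t}\leq\frac{C_k}r\|W\|_{H^k_t}+C_{k,n}r^n.$$
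Taking $n>C_k$ yields $\|W\|_{H^k_t}\leq C_{k,n}r^{n+1}$, uniformly in $\delta$. The case $k=2$ gives an interval of existence independent of $\delta$, and we let $\delta\to0$.
\end{proof}

The second lemma provides stability over long times. It combines the pointwise decay given by Klainerman's rotation fields with a weight that reflects the finite speed of sound.

\begin{lem}\label{l:stab}
For each $C_0$ there is $C_1$, depending only on $C_0$, $K$, $t_0$ and $\mu$, such that the following holds. Let $t_0\leq t_a<t_b$, $M\geq2$ and $1\leq d\leq M$, with $\log(t_b/t_a)\leq M$, $\nu t_b\leq d^2$ and $\nu\leq M^{-2C_1}$. Assume that, on $[t_a,t_b]$,
\begin{gather*}
1\leq\bar\sigma\leq C_0,\qquad\|\Gamma^I(\bar V-V_*)\|_{L^\infty}\leq M/t\quad\hbox{for }|I|\leq K+2,\\
\int_{t_a}^{t_b}b\,dt\leq\log M,\quad\hbox{where }\ b=\|\nabla\bar V\|_{L^\infty}+\|\bar V-V_*\|_{L^\infty(r\leq t-d)}.
\end{gather*}
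If
$$\iota:=\|V(t_b)-\bar V(t_b)\|_{t_b,d}+\int_{t_a}^{t_b}\|\cR_\nu(\bar V)\|_{t,d}\,dt\leq M^{-2C_1},$$
then the solution $V$ of \eqref{eq:sys} exists on $[t_a,t_b]$, and
$$\|V-\bar V\|_{t,d}+t\|V-\bar V\|_{W^{1,\infty}}\leq M^{C_1}\iota.$$
\end{lem}
\begin{proof}
Let $W=V-\bar V$, $\|W\|=\|W\|_{t,d}$ and $\mathsf w=\max(1,(t-r)/d)$. We have $\langle r\rangle\mathsf w\gtrsim t/d$. So Sobolev's inequality, on $\R\times\mathbb S^2$ and on the unit ball, gives
\begin{equation}\label{eq:sob}
\|\Gamma^IW\|_{L^\infty}\lesssim\frac dt\|W\|\quad\hbox{for }|I|\leq K-3.
\end{equation}
Rank the derivatives $\Gamma^I$ first by their order, then by their number of rotations. The system being rotation invariant, we may apply $\Gamma^I$ to the equation for $W$ using Leibniz's rule, and multiply by $\mathsf w^2\Gamma^IW$. Let $e_I=\|\mathsf w\Gamma^IW\|_{L^2}$.

Since $\d_t\mathsf w=|\nabla\mathsf w|$, the derivatives of the weight contribute only through the excess of $|u|+c$ over $1$ in the region $r\leq t-d$. The other linear inviscid terms either involve a derivative of $W$ of the same rank as $I$, with a coefficient $O(|\nabla\bar V|)$, or one of lower rank, with a coefficient $O(M/t)$. By \eqref{eq:sob}, the nonlinear inviscid terms give $O(d\|W\|^3/t)$.

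The viscous term gives a dissipation, an error $O(\nu d^{-2}e_I^2)$ due to the weight, and commutators with coefficients $O(\nu M^C/t)$. The latter contain at most $K+1$ derivatives of the velocity. As $\nu\leq M^{-2C_1}$, they are controlled by the dissipation and the energy.

Set $E=\sum_IM^{-C_2\operatorname{rank}I}e_I^2$, with $C_2$ large. We obtain
$$-\frac{dE}{dt}\lesssim\Bigl(b+\frac1{Mt}+\frac\nu{d^2}\Bigr)E+\frac{M^C}tE^{3/2}+E^{1/2}\|\cR_\nu(\bar V)\|_{t,d}.$$
Gronwall's lemma, a continuity argument and \eqref{eq:sob} complete the proof.
\end{proof}

\end{document}
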